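\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{con}[thm]{Conventions}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
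\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}

\begin{document}
\title[Dense rational curves on Calabi--Yau manifolds]{Stable logarithmic maps and dense rational curves on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle \setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{Background on rational curves on Calabi--Yau manifolds}
A simply connected projective manifold with trivial canonical bundle is expected to contain a rational curve. Such a manifold is not uniruled, so the most one can ask for is that the union of its rational curves be Zariski dense. This stronger question is tied to the conjectures of Kobayashi and Lang; see Voisin's survey \cite{V1}.

For K3 surfaces, existence is due to Bogomolov and Mumford \cite{MoMu}. X.~Chen \cite{XC} studied rational curves by degenerating the surface to a union of two rational surfaces. Density on every projective K3 surface was completed by X.~Chen, Gounelas and Liedtke \cite{CGL}. In dimension three, Clemens \cite{Cl} and Katz \cite{Ka2} found infinitely many rigid rational curves on the very general quintic, starting from curves on quartic surfaces. Heath-Brown and Wilson \cite{HW} proved existence on threefolds of large Picard number.

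Degeneration offers a method which depends neither on K3 surfaces nor on the Picard number. Kawamata and Namikawa \cite{KN} and Tyurin \cite{Ty} obtained Calabi--Yau manifolds by smoothing two varieties glued along an anticanonical divisor. Limits of curves in such a family are described by the relative stable maps of J.~Li \cite{Li}, and by the stable log maps of Q.~Chen \cite{Ch}, Abramovich--Chen \cite{AC} and Gross--Siebert \cite{GS}. The difficulty is to find enough limit curves when the two components are not given by explicit equations.

\subsection{The approach and main results of this paper}
We prove density of rational curves for smoothings of this kind in every dimension $n\geq 3$. The components are almost arbitrary, and the positivity we require does not grow with $n$.

A \textit{Tyurin variety} will mean a normal crossings union $X_0=V_1\cup_D V_2$ of two connected projective manifolds of dimension $n\geq 3$, where $D$ is a smooth connected anticanonical divisor in each $V_i$, and $H^1(D,\sO_D)=0$. Put
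\[T^1=N_{D/V_1}\otimes N_{D/V_2}.\]
If $s\in H^0(D,T^1)$ has smooth zero divisor $\Gamma$, we write
\[Y_s=\Bl_\Gamma V_1\cup_D V_2,\]
where $D$ is identified with its strict transform. A \textit{smoothing of $Y_s$} is a flat projective family $\sY\to S$ over a smooth connected pointed curve $(S,0)$, with $\sY$ smooth, fiber $Y_s$ over $0$, and all other fibers smooth. Every projective deformation of $X_0$ whose class in $H^0(D,T^1)$ is $s$ gives one; see Observation \ref{obs:Small}.

We say that a variety is \textit{generically a $\PP^1$-bundle} if some dense open subset of it has a smooth proper morphism with fibers $\PP^1$. These fibers have anticanonical degree two. A projective manifold of dimension at least two and Picard number one is never generically a $\PP^1$-bundle.

\begin{thm}\label{thm:Main}
Let $X_0=V_1\cup_D V_2$ be a Tyurin variety such that $V_1$ is not generically a $\PP^1$-bundle. Let $W\subset H^0(D,T^1)$ be a subspace containing a product $W_1\cdot W_2\cdot W_3$ of three very ample linear systems. Then for very general $s\in W$ and every smoothing $\sY\to S$ of $Y_s$, the union of the rational curves on a very general fiber is Zariski dense.
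\end{thm}

The proof produces curves whose moduli spaces have the expected dimension $n-3$. The theorem applies to two standard constructions.

\begin{cor}\label{cor:Anti}
Let $F$ be a projective manifold of dimension at least four. Assume that $-K_F$ is a sum of four very ample divisors, or that $F$ has Picard number one and $-K_F$ is a sum of three. Then rational curves are Zariski dense on a very general member of $|-K_F|$, and every member contains a rational curve.
\end{cor}

\begin{cor}\label{cor:Double}
Let $V$ be a projective manifold of dimension at least three which is not generically a $\PP^1$-bundle. Assume that $-K_V$ is a sum of two very ample divisors. Then rational curves are Zariski dense on the double cover of $V$ branched along a very general member of $|-2K_V|$.
\end{cor}

\begin{rem}
Theorem \ref{thm:Main} falls short of a statement for all Tyurin degenerations. The method needs the divisor $\Gamma$ to move, so it gives nothing when $T^1$ is trivial. It also does not reach anticanonical divisors in Fano manifolds of Picard number one and index at most two.
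\end{rem}

Our limit curves are chains which pass back and forth between $V_1$ and $V_2$, with equal contact orders at each crossing of $D$. Every other intersection with $D$ is transverse and lies on $\Gamma$. This role of $\Gamma$ already appears in Katz's study of lines on a degenerating quintic \cite{Ka1}.

A family of rational curves meeting $D$ at two moving points defines a correspondence on $D$ which rescales the volume form by a constant. This is Voisin's construction of $K$-correspondences \cite{V2}. We use it also for curves with a third intersection point, constrained to lie on a member of $W_2$. The resulting correspondences vary with that member. The key step is Lemma \ref{lem:Rigid}, which shows by a trace argument in the manner of Mumford \cite{Mu} that a finite volume preserving equivalence relation on $D$ cannot vary. Our correspondences therefore have infinite orbits, and there are arbitrarily long chains. The systems $W_1$ and $W_3$ close up their two ends. Finally, the finiteness of the stack of stable log maps over the stack of usual stable maps, a property established in \cite{Ch} and extended to degenerations in later work, turns a dimension count into a smoothing of the chain.

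\subsection{Outline of the paper}
Section \ref{sec:Regular} constructs unobstructed rational curves meeting an anticanonical divisor at two or three points. In Section \ref{sec:Chains} we introduce good chains, and show that they persist when $s$ varies. Section \ref{sec:Orbits} proves that the orbits are infinite, and Section \ref{sec:Dense} deduces that good chains are dense. They are smoothed in Section \ref{sec:Smooth}, where the results above are proved. The appendix states the facts on stable log maps that we use.

\subsection{Conventions}
We work over $\C$. Very general means outside a countable union of proper closed subsets.

Let $\kk\subset\C$ be a countable algebraically closed field. A complex point of a variety defined over $\kk$ is \textit{generic over $\kk$} if it lies on no nowhere dense closed subset defined over $\kk$. The group $\Aut(\C/\kk)$ is transitive on the generic points of an irreducible variety. We fix such a field $\kk_0$ over which $V_1$, $V_2$, $D$, $W$, the $W_i$, and an ample divisor $H$ on each $V_i$ are defined.

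By adjunction $K_D$ is trivial, so $D$ is not uniruled. We fix a nowhere vanishing $(n-1)$-form $\Omega$ on $D$. For standard facts on free rational curves we refer to \cite[II.3]{Ko}.

\section{Regular curves on an anticanonical pair}\label{sec:Regular}
In this section $V$ is a connected projective manifold of dimension $n\geq3$, and $D\in|-K_V|$ is smooth and connected. Write $\Theta=T_V(-\log D)$. Its determinant is trivialized by the logarithmic $n$-form with residue $\Omega$.

\subsection{Deformations of regular curves}

\begin{defn}
A \textit{curve of type $(c_1,\dots,c_r)$} is a non-constant morphism $u:\PP^1\to V$ with image not contained in $D$, together with distinct points $\zeta_1,\dots,\zeta_r$ such that $u^*D=\sum c_i\zeta_i$ and all $c_i>0$. It is \textit{regular} if $u^*\Theta$ is trivial. We write $\ev_i(u)=u(\zeta_i)\in D$.
\end{defn}

Denote by $\sH$ the scheme of such morphisms with the $\zeta_i$ held fixed. Its tangent and obstruction spaces at $u$ are $H^0(u^*\Theta)$ and $H^1(u^*\Theta)$. Regularity is an open condition. Along $D$ there is an exact sequence
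\begin{equation}\label{equ:Euler}
0\to\sO_D\to\Theta|_D\to T_D\to0,
\end{equation}
in which $1$ maps to $x\partial_x$, for any local equation $x$ of $D$. If $u$ is regular, let $e_i\in H^0(u^*\Theta)$ be the unique section whose value at $\zeta_i$ is $x\partial_x$.

\begin{lem}\label{lem:Regular}
Let $u$ be a regular curve of type $(c_1,\dots,c_r)$. Then $r\geq2$, and the following hold.
\begin{enumerate}
\item The scheme $\sH$ is smooth of dimension $n$ at $u$. Each $\ev_i:\sH\to D$ is smooth there, and $e_i$ spans the kernel of its differential.
\item The moduli stack of curves of this type is smooth of dimension $n-3+r$ at $u$, and each $\ev_i$ is smooth on it.
\item We have $\sum c_ie_i=0$, and $\sum c_i\ev_i^*\Omega=0$ on the regular locus of $\sH$.
\end{enumerate}
\end{lem}
\begin{proof}
The differential of $u$ is a non-zero element of $H^0(u^*\Theta)\otimes H^0(\omega_{\PP^1}(\sum\zeta_i))$, so $r\geq2$. Its residue at $\zeta_i$ is $c_ie_i$. In a coordinate $\zeta$ in which all $\zeta_i$ are finite, this reads
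\begin{equation}\label{equ:Tangent}
du=\sum_i c_ie_i\,\frac{d\zeta}{\zeta-\zeta_i},\qquad \sum_i c_ie_i=0.
\end{equation}
Statements (1) and (2) follow from $H^1(u^*\Theta)=0$ and (\ref{equ:Euler}). The logarithmic volume form defines a single volume element $\mathrm{vol}$ on $H^0(u^*\Theta)$, whichever point of $\PP^1$ we evaluate at. Evaluating at $\zeta_i$ gives $\ev_i^*\Omega=\iota_{e_i}\mathrm{vol}$. So (3) follows from (\ref{equ:Tangent}).
\end{proof}

\begin{lem}\label{lem:Dominant}
Fix $\zeta_0\in\PP^1$ different from the $\zeta_i$. Let $Z\subset\sH$ be an irreducible subvariety on which $u\mapsto u(\zeta_0)$ dominates $V$. Then a general $u\in Z$ is regular.
\end{lem}
\begin{proof}
By generic smoothness, the sections of $u^*\Theta$ generate it at $\zeta_0$. A bundle of degree zero on $\PP^1$ with this property is trivial.
\end{proof}

\subsection{Cylinders and pants}

\begin{defn}
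A \textit{cylinder} is a regular curve with $r=2$. A \textit{pair of pants} is a regular curve with $r=3$ for which $e_1,e_2,e_3$ are pairwise linearly independent.
\end{defn}

By Lemma \ref{lem:Regular}, cylinders form a smooth stack of dimension $n-1$, and both evaluation maps are \'etale. Composing a cylinder of type $(c_1,c_2)$ with the degree $m$ cover branched at $\zeta_1,\zeta_2$ gives a cylinder of type $(mc_1,mc_2)$.

\begin{lem}\label{lem:Birational}
Let $u$ be a regular curve with $r=3$ which is birational onto its image. Then a general deformation of $u$ is a pair of pants.
\end{lem}
\begin{proof}
Suppose not. The $e_i$ are non-zero and satisfy $\sum c_ie_i=0$, so all three are proportional on a neighborhood of $u$ in $\sH$. By (\ref{equ:Tangent}), the section $e_1$ is then tangent to the curve at a general point. Hence the image of the curve is constant along the integral curves of the nowhere vanishing vector field $e_1$ on $\sH$. But only finitely many points of $\sH$ map birationally onto a given curve, since $\zeta_1,\zeta_2,\zeta_3$ must go to the three points of its normalization lying over $D$.
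\end{proof}

\begin{prop}\label{prop:Exist}
There is a cylinder of type $(1,b)$ on $V$ for some $b\geq1$. If $V$ is not generically a $\PP^1$-bundle, there is also a pair of pants of type $(1,1,a)$ for some $a\geq1$.
\end{prop}
\begin{proof}
Assume that $V$, $D$ and an ample divisor $H$ are defined over $\kk_0$.

\textbf{Step 1: Curves of minimal degree.}
Since $K_V\cdot H^{n-1}<0$, the variety $V$ is uniruled \cite{MM}. Let $h$ be the least $H$-degree of a free rational curve. Let $V^\circ$ be the complement of the closure of the locus swept out by non-free rational curves of degree at most $h$. This open set meets $D$. Otherwise $D$ would be a component of that closure, and so would be uniruled.

A genus zero stable map of degree $h$, with one marking which maps to $V^\circ$, has a free component. By the choice of $h$, it has irreducible source and is birational onto its image. So if $\sU$ is the space of one-pointed free curves of degree $h$, the evaluation $\sU\to V$ is proper over $V^\circ$.

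\textbf{Step 2: Prescribing the intersection with $D$.}
Let $x\in V$ be generic over $\kk_0$. Let $M$ be a component of the space of morphisms $u:\PP^1\to V$ of degree $h$ with $u(\infty)=x$. It is smooth of dimension $d=\deg u^*D\geq2$. The affine group $\Aff$ acts on it, and $M/\Aff$ is proper by Step 1. Consider the equivariant morphism
\[w:M\to\operatorname{Sym}^d\mathbb{A}^1,\qquad u\mapsto u^*D.\]
If $w(u)$ is supported on $\Q$, then $u$ is regular, by Lemma \ref{lem:Dominant} applied to the closure of $u$ over $\kk_0$ with $\zeta_0=\infty$. A regular curve has $r\geq2$. After translating, we see that no $w(u)$ is supported at one point. Thus $w$ descends to a morphism $\bar w$ from $M/\Aff$ to the weighted projective stack with weights $2,\dots,d$.

A fiber of $w$ is a fiber of $\bar w$, so it is proper. It is a family of morphisms from $\PP^1$ which all send $\infty$ to $x$, so it is finite by the rigidity lemma. The source and target of $\bar w$ are proper of dimension $d-2$. Therefore $\bar w$ and $w$ are surjective.

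This gives a cylinder of type $(1,d-1)$. If $d\geq3$ for some choice of $M$, it also gives a regular curve of type $(1,1,d-2)$ which is birational onto its image, and Lemma \ref{lem:Birational} applies.

\textbf{Step 3: The case where $d=2$ for every $M$.}
Now all free curves of degree $h$ have trivial normal bundle, so $\sU\to V$ is \'etale. If it had degree one it would be an open immersion, and $V$ would be generically a $\PP^1$-bundle. So it has degree at least two, and it is finite over $V^\circ$.

Let $q\in D$ be generic over $\kk_0$, and choose two points of $\sU$ over $q$, lying on curves $C_1$ and $C_2$. The closure over $\kk_0$ of each $C_i$ in its family sweeps out an irreducible set which contains $D$ and is not equal to $D$. Hence $C_i$ is generic in its family, and is a cylinder of type $(1,1)$. Its two contact points have distinct images, because $\ev_1^*\Omega=-\ev_2^*\Omega$. It follows that $C_1\neq C_2$.

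Join $C_1$ and $C_2$ at $q$ through a contracted $\PP^1$ carrying a marking of contact order two. A gluing of this kind was used on surfaces in \cite{CZ}. By Section \ref{ss:Pairs}, this is the underlying map of a stable log map $f$. The bundle $f^*\Theta$ is trivial on each component of a tree, hence is trivial. So $f$ is unobstructed and deforms to a regular curve of type $(1,1,2)$. This curve is birational onto its image, since the limit cycle $C_1+C_2$ is reduced. We conclude by Lemma \ref{lem:Birational}.
\end{proof}

\section{Chains of curves on a Tyurin variety}\label{sec:Chains}
From now until the proof of Theorem \ref{thm:Main} is complete, we keep its hypotheses.

\subsection{Good chains}

\begin{defn}
A \textit{chain} is a sequence $u_1,\dots,u_\ell$ of regular curves lying alternately in $V_1$ and $V_2$, with the following data. For each $j<\ell$, a contact point of $u_j$ is identified with a contact point of $u_{j+1}$ having the same order and the same image in $D$. No contact point is used twice. These identified points are the \textit{junctions}. All remaining contact points have order one, and are called \textit{caps}.
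\end{defn}

Fix the discrete data of a chain with $r$ labeled caps, and let $\sC$ be the stack of such chains. By Lemma \ref{lem:Regular}(2), it is smooth of dimension
\[\ell(n-3)+r+2(\ell-1)-(\ell-1)(n-1)=n-3+r.\]
For $s\in W$, let $\sC_s\subset\sC$ be the locus where $s$ vanishes at all caps. It is locally defined by $r$ equations.

\begin{defn}
A chain $c\in\sC_s$ is \textit{good for $s$} if $s$ vanishes at none of its junctions, and $\sC_s$ has dimension $n-3$ at $c$. We call $s$ \textit{rich} if the components in $V_1$ of all chains good for $s$ have Zariski dense union in $V_1$.
\end{defn}

These notions make sense whether or not the zero divisor of $s$ is smooth.

\subsection{Varying the section}

\begin{lem}\label{lem:Open}
If one section $s^\circ\in W$ is rich, then a very general $s\in W$ is rich.
\end{lem}
\begin{proof}
Let $\sG\subset\sC\times W$ be the locus of pairs $(c,s)$ with $c$ good for $s$. It is open in the zero locus of the $r$ cap equations, by semicontinuity of fiber dimension. These equations form a regular sequence on the fibers at points of $\sG$, so $\sG\to W$ is flat.

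Fix $\delta>0$. There are finitely many chains good for $s^\circ$ whose components in $V_1$ lie on no common member of $|\delta H|$. This is an open condition on the fiber product over $W$ of the corresponding stacks $\sG$. By flatness, such a collection exists for all $s$ in a non-empty open subset of $W$. Now intersect these subsets over all $\delta$.
\end{proof}

\section{Correspondences with infinite orbits}\label{sec:Orbits}
We will show that a general product $s_1s_2s_3$ is rich. This section involves only the middle factor.

\subsection{Links}

\begin{con}
Using Proposition \ref{prop:Exist}, fix an irreducible component $P$ of the space of pairs of pants of type $(1,1,a)$ on $V_1$, and an irreducible component $\sQ$ of the space of cylinders of type $(1,b)$ on $V_2$. Both are defined over $\kk_0$. Let $s_2\in W_2$ be generic over $\kk_0$, let $\Gamma_2$ be its zero divisor, and let $\kk$ be the algebraic closure of $\kk_0(s_2)$ in $\C$. Put
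\[\sP=\{u\in P\mid \ev_2(u)\in\Gamma_2\}.\]
This is non-empty of pure dimension $n-1$, since $\ev_2$ is smooth. The strict transform of $D$ in $\widetilde V_1=\Bl_{\Gamma_2}V_1$ is again anticanonical.
\end{con}

\begin{lem}\label{lem:Link}
Let $u\in\sP$ be generic over $\kk$. Then $\ev_1,\ev_3:\sP\to D$ are \'etale at $u$, and the image of $u$ contains a point of $V_1$ generic over $\kk$. The strict transform of $u$ is a cylinder of type $(1,a)$ on $\widetilde V_1$.
\end{lem}
\begin{proof}
By counting transcendence degrees, the pair $(u,s_2)$ is generic over $\kk_0$ in the vector bundle $\{(u,s)\mid s(\ev_2(u))=0\}$ over $P$. We have $d\ev_2(e_3)\neq0$, and $W_2$ separates tangent vectors. So $ds_2(d\ev_2(e_3))\neq0$. The tangent space to $\sP$ at $u$ is therefore a hyperplane $\Lambda\subset H^0(u^*\Theta)$ which contains $e_2$ but not $e_3$. Since $e_1+e_2+ae_3=0$, it does not contain $e_1$. This proves that $\ev_1$ and $\ev_3$ are \'etale at $u$.

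By (\ref{equ:Tangent}), the tangent vector of $u$ at $\zeta$ is congruent modulo $\Lambda$ to
\[a\Big(\frac1{\zeta-\zeta_3}-\frac1{\zeta-\zeta_1}\Big)e_3\neq0.\]
So the curves in the component of $\sP$ through $u$ sweep out a dense subset of $V_1$, which gives the second claim.

The points $\ev_1(u)$ and $\ev_3(u)$ are generic over $\kk$, so they are not on $\Gamma_2$. At $\zeta_2$ the curve is transverse to $D$. There its strict transform meets the exceptional divisor transversally and misses the strict transform of $D$. Thus the strict transform has type $(1,a)$. After reparameterizing by $\G_m$, Lemma \ref{lem:Dominant} shows that it is regular.
\end{proof}

\begin{defn}
A \textit{link} is a point of $\sP$ or $\sQ$ which is generic over $\kk$. Its \textit{ends} are $\zeta_1,\zeta_3$ in the first case and $\zeta_1,\zeta_2$ in the second. Its \textit{$m$-th multiple} is its composition with the degree $m$ cover branched at the ends.

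A \textit{string} from $y_0$ to $y_\ell$ is a sequence $u_1,\dots,u_\ell$ of multiples of links, with $\ell>0$ even, such that:
\begin{enumerate}
\item $u_j$ lies in $V_1$ for $j$ odd, and in $V_2$ for $j$ even;
\item the ends of $u_j$, taken in a chosen order, map to points $y_{j-1},y_j\in D$ with contact orders $c_{j-1},c_j$;
\item $c_0=c_\ell=1$.
\end{enumerate}
\end{defn}

A string is a chain. Its junctions map to $y_1,\dots,y_{\ell-1}$. Its caps are the two \textit{outer caps} at $y_0$ and $y_\ell$, and the \textit{inner caps}, which are the preimages of the points $\zeta_2$ on the components in $V_1$. The inner caps map to $\Gamma_2$, while all $y_j$ are generic over $\kk$.

\begin{obs}\label{obs:String}
A string is a generic point of a smooth irreducible variety $\sT$ of dimension $n-1$ over $\kk$, which is open in a fiber product of copies of $\sP$ and $\sQ$. The maps $y_j:\sT\to D$ are \'etale. Lemmas \ref{lem:Regular}(3) and \ref{lem:Link} give
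\begin{equation}\label{equ:Multiplier}
c_j\,y_j^*\Omega=(-1)^j\,y_0^*\Omega.
\end{equation}
If $y_i=y_j$ for a string, then $y_i=y_j$ on all of $\sT$. In that case $c_i=c_j$, and $i-j$ is even.
\end{obs}

\subsection{The graph of short strings}

\begin{constr}
Let $G$ be the directed graph whose vertices are the points of $D$ generic over $\kk$, with an edge $p\to p'$ whenever there is a string of length at most four from $p$ to $p'$. Finitely many edges leave each vertex. At least one does, since we may use links of $\sP,\sQ,\sP,\sQ$ with the contact orders
\begin{equation}\label{equ:Block}
(c_0,\dots,c_4)=(1,\,a,\,ab,\,b,\,1).
\end{equation}
Denote by $R(p)$ the set of end points of directed paths of positive length starting at $p$. The group $\Aut(\C/\kk)$ acts on $G$ and is transitive on vertices. So the cardinality of $R(p)$ does not depend on $p$.
\end{constr}

\begin{prop}\label{prop:Infinite}
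The set $R(p)$ is infinite.
\end{prop}

The proof takes up the rest of this section. Assume, for a contradiction, that $R(p)$ has finite cardinality $\mu\geq1$.

If $p'\in R(p)$, then $R(p')\subset R(p)$, and so $R(p')=R(p)$. In particular $p'\in R(p')$. By transitivity the same holds for every vertex, so $p\in R(p)=R(p')$. Thus the sets $R(p)$ are the classes of an equivalence relation.

\subsection{Rigidity of a finite relation}
We now let $s_2$ range over all points of $W_2$ generic over $\kk_0$. The triples $(s_2,p,p')$ with $p'\in R(p)$ form finitely many orbits of $\Aut(\C/\kk_0)$. Let $\sR\subset W_2\times D\times D$ be their Zariski closure. Each component of $\sR$ is dominant and generically finite over $W_2\times D$. Over a generic point $(s_2,p)$, the projection is \'etale with fiber $R(p)$. In an analytic neighborhood of that point, $\sR$ is the union of the graphs of $\mu$ holomorphic maps $\sigma(s,\cdot)$, which we call its \textit{branches}. By (\ref{equ:Multiplier}), each satisfies $\sigma(s,\cdot)^*\Omega=\Omega$.

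\begin{lem}\label{lem:Rigid}
At a generic point $(s_2,p)$, the derivative of every branch with respect to $s$ is zero.
\end{lem}
\begin{proof}
Fix a direction $\dot s\in W_2$. To a branch $\sigma$ we attach the local vector field
\[v_\sigma=(d_p\sigma)^{-1}\big(\partial_{\dot s}\sigma\big)\]
on $D=\{s_2\}\times D$. Regard $\sigma^*\Omega$ as a form on an open subset of $W_2\times D$. Since $\sigma(s_2,\cdot)$ preserves $\Omega$, we have
\[\big(\iota_{\dot s}\,\sigma^*\Omega\big)\big|_{\{s_2\}\times D}=\iota_{v_\sigma}\Omega.\]

Pull back $\Omega$ from the last factor to a resolution of $\sR$, and take its trace along the proper generically finite map to $W_2\times D$. The trace of a holomorphic form is holomorphic, and this one is locally $\sum_\sigma\sigma^*\Omega$. So $\sum_\sigma\iota_{v_\sigma}\Omega$ extends to a holomorphic $(n-2)$-form on $D$. By Hodge symmetry and Serre duality,
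\[h^0(D,\Omega_D^{n-2})=h^{n-2}(D,\sO_D)=h^1(D,\sO_D)=0.\]
Hence at every generic point
\begin{equation}\label{equ:Trace}
\sum_\sigma v_\sigma=0.
\end{equation}

Now fix a branch $\tau$ at $(s_2,p)$, and put $p'=\tau(s_2,p)$. Because $R$ is an equivalence relation and generic points are dense, the composites $\sigma'\circ\tau$ run once through the branches at $(s_2,p)$ as $\sigma'$ runs through the branches at $(s_2,p')$. The chain rule gives
\[v_{\sigma'\circ\tau}(p)=v_\tau(p)+(d_p\tau)^{-1}v_{\sigma'}(p').\]
Summing over $\sigma'$ and using (\ref{equ:Trace}) at both $p$ and $p'$, we obtain $\mu\, v_\tau(p)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Infinite}}
We exhibit a branch which does depend on $s$. Starting at a vertex $p$, choose the first two members of a string with contact orders (\ref{equ:Block}), and let $q=y_2$. Since $q$ is generic over $\kk$, the section $s_2$ is generic over the algebraic closure of $\kk_0(q)$.

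The fiber $\ev_3^{-1}(q)\subset P$ is a smooth curve with tangent vector $e_3$, and $\ev_2$ is an immersion on it. The image of one of its components contains a point of $D$ generic over $\kk_0$. As $D$ is not uniruled, this image is not contained in a line of the embedding given by $W_2$. So the general hyperplane section $\Gamma_2$ meets it in at least two points. We get $u,u'\in\sP$ with
\[\ev_3(u)=\ev_3(u')=q,\qquad \ev_2(u)\neq\ev_2(u').\]
Both are links, since they lie over a generic point of $D$. Use each of them as third member, and complete the two strings by links of $\sQ$. Call their end points $y$ and $y'$. Then $y,y'\in R(p)$, and therefore $y'\in R(y)$.

Consider the variety of configurations consisting of a section in $W_2$, two pairs of pants capped on its zero divisor with equal $\ev_3$, and the two cylinders attached to them. It is defined over $\kk_0$. By Lemma \ref{lem:Link}, at our configuration it is \'etale over $W_2\times D$ by the map recording the section and $y$. Our configuration is generic on it. Hence all nearby configurations give points of $\sR$, and they lie on one branch $\tau$ with $\tau(s_2,y)=y'$.

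Choose $\dot s\in W_2$ vanishing at $\ev_2(u)$ but not at $\ev_2(u')$, and move the section along $s_2+t\dot s$. We may keep $u$, $q$ and $y$ fixed. The curve $u'$ must then move inside $\ev_3^{-1}(q)$ with non-zero velocity, which is a multiple of $e_3$. Since $e_3$ and $e_1$ are independent, the point $\ev_1(u')$ has non-zero velocity. The evaluation maps of $\sQ$ are \'etale, so $y'$ has non-zero velocity as well. Thus $\partial_{\dot s}\tau(s_2,y)\neq0$, contradicting Lemma \ref{lem:Rigid}. \qed

\section{The density of good chains}\label{sec:Dense}

\subsection{Long strings}

\begin{lem}\label{lem:Long}
For every $N\geq1$ there are distinct vertices $p_{-N},\dots,p_N$ of $G$, and a string from $p_i$ to $p_{i+1}$ for each $i<N$, such that no junction of these strings maps to any of the $p_j$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:Infinite}, and since finitely many edges leave each vertex, there is a directed path $p_{-N}\to\dots\to p_N$ which is shortest among the paths with these end points. Represent each edge by a string of least possible length.

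Suppose that a junction of the string from $p_i$ to $p_{i+1}$ maps to $p_j$. Apply Observation \ref{obs:String} to the concatenation of all the strings. It shows that this junction has contact order one and even position. So it cuts the string into two strings of length two, giving edges $p_i\to p_j$ and $p_j\to p_{i+1}$. If $j<i$ or $j>i+1$, one of these edges shortens the path. If $j=i$ or $j=i+1$, one of them is a shorter string from $p_i$ to $p_{i+1}$. Both are impossible.
\end{proof}

\subsection{Closing the ends}
For $p\in D$, write $W_i(p)\subset W_i$ for the hyperplane of sections vanishing at $p$. Distinct points give distinct hyperplanes.

\begin{lem}\label{lem:Close}
Let $c$ be a string from $p$ to $p'\neq p$, none of whose junctions maps to $p$ or $p'$. Then a very general pair $(s_1,s_3)\in W_1(p)\times W_3(p')$ is generic over $\kk$ in $W_1\times W_3$, and $c$ is good for $s_1s_2s_3$.
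\end{lem}
\begin{proof}
Let $\sT$ be as in Observation \ref{obs:String}. The triple $(c,s_1,s_3)$ is generic over $\kk$ in the vector bundle $J\to\sT$ defined by $s_1(y_0)=s_3(y_\ell)=0$. The differentials $ds_1(p)$ and $ds_3(p')$ are general covectors, the maps $y_0,y_\ell$ are \'etale, and $\dim\sT\geq2$. So the two equations have independent differentials on $\sT$ at $c$. Hence $J\to W_1\times W_3$ is smooth at our triple, and $(s_1,s_3)$ is generic over $\kk$.

Put $s=s_1s_2s_3$. The inner caps map to $\Gamma_2$, so their images differ from $p$ and $p'$. Among all caps and junctions, $s_1$ therefore vanishes only at the first outer cap, $s_3$ only at the second, and $s_2$ exactly at the inner caps. In particular $s$ vanishes at no junction.

Near $c$, the locus $\sC_s$ consists of the chains whose inner caps lie on $\Gamma_2$ and whose outer caps satisfy $s_1=0$ and $s_3=0$ respectively. By taking strict transforms, the chains satisfying the first condition become chains of cylinders on $\widetilde V_1$ and $V_2$; here we use Lemma \ref{lem:Link} and the fact that multiples of cylinders are cylinders. These form a smooth stack of dimension $n-1$, and $\sT$ is \'etale over it at $c$, because both are \'etale over $D$. The two remaining equations cut the dimension down to $n-3$.
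\end{proof}

\subsection{A rich section}

\begin{prop}\label{prop:Rich}
If $(s_1,s_3)\in W_1\times W_3$ is generic over $\kk$, then $s_1s_2s_3$ is rich. Consequently a very general $s\in W$ is rich.
\end{prop}
\begin{proof}
Suppose that the components in $V_1$ of the chains good for $s_1s_2s_3$ have closure $Z\neq V_1$. This set is stable under $\Aut(\C/\kk(s_1,s_3))$, so it is defined over $\kk(s_1,s_3)$. Clearing denominators, we find $\delta>0$ and a non-zero polynomial map
\[\Phi:W_1\times W_3\to H^0(V_1,\delta H),\]
defined over $\kk$, such that $\Phi(s_1,s_3)$ vanishes on $Z$. By conjugation, for \textit{every} pair $(s_1,s_3)$ generic over $\kk$, the section $\Phi(s_1,s_3)$ vanishes on the components in $V_1$ of all chains good for $s_1s_2s_3$.

Take $N>\deg\Phi$, and take strings as in Lemma \ref{lem:Long}. By Lemma \ref{lem:Link}, the first component of the string from $p_0$ to $p_1$ passes through a point $x\in V_1$ generic over $\kk$. After trivializing $\sO(\delta H)$ at $x$, evaluation at $x$ turns $\Phi$ into a polynomial function $\phi$ on $W_1\times W_3$. It is non-zero since $x$ is generic, and its degree is less than $N$.

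For $1\leq i,j\leq N$, the concatenated string from $p_{-i}$ to $p_j$ passes through $x$ and satisfies the hypotheses of Lemma \ref{lem:Close}. Therefore $\phi$ vanishes on
\[W_1(p_{-i})\times W_3(p_j)\qquad\text{for all }1\leq i,j\leq N.\]
For fixed $s_3\in W_3(p_j)$, the polynomial $\phi(\cdot,s_3)$ vanishes on $N$ distinct hyperplanes, so it is zero. Then for any fixed $s_1$, the polynomial $\phi(s_1,\cdot)$ vanishes on $N$ distinct hyperplanes, so it is zero too. This contradicts $\phi\neq0$.

The last assertion follows from Lemma \ref{lem:Open}.
\end{proof}

\section{Smoothing good chains}\label{sec:Smooth}

\subsection{The dimension count}
Let $s\in W$ have smooth zero divisor $\Gamma$, and let $\sY\to S$ be a smoothing of $Y_s$. Denote by $\sK(\sY/S)$ the stack of unmarked genus zero stable log maps, as in Section \ref{ss:Degenerations}.

\begin{constr}\label{cons:Lift}
Let $c$ be a chain with all caps on $\Gamma$ and no junction on $\Gamma$. Replace its components in $V_1$ by their strict transforms in $\Bl_\Gamma V_1$. These meet $D$ only at the junctions. At each cap of a component in $V_2$, attach the fiber of the exceptional divisor over that point of $\Gamma$. This fiber meets $D$ once and transversally. We obtain a genus zero stable map $f_c$ to $Y_s$.

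No component of $f_c$ maps into $D$, and the preimage of $D$ is the set of nodes. At each node, the two branches map to different components of $Y_s$ with equal contact orders. So $f_c$ underlies a point of $\sK(\sY/S)$.
\end{constr}

\begin{prop}\label{prop:Smooth}
Assume that $c$ is good for $s$. Then every irreducible component of $\sK(\sY/S)$ through a point over $f_c$ has dimension $n-2$ and dominates $S$.
\end{prop}
\begin{proof}
Consider a nearby stable log map in the fiber over $0$, with underlying map $f'$. No node of $f_c$ is smoothed in $f'$, since its two branches map to different components of $Y_s$ and neither maps into $D$. Each component of $f'$ meets $D$ only at the nodes, by Section \ref{ss:Degenerations}(3). So the contact orders are unchanged.

The exceptional fibers deform to exceptional fibers. The other components in $\Bl_\Gamma V_1$ still meet the exceptional divisor transversally and away from $D$. It follows that $f'=f_{c'}$ for some $c'\in\sC_s$ near $c$. The underlying maps therefore form a family of dimension at most $n-3$.

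Forgetting the log structure is a finite morphism, so the fiber of $\sK(\sY/S)$ over $0$ has dimension at most $n-3$ at our point. On the other hand, $K_{\sY}$ is trivial on both components of $Y_s$. By Section \ref{ss:Degenerations}(2), every component of $\sK(\sY/S)$ through our point has dimension at least $n-2$. The statement follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}
The system $W$ has no base points. By Bertini's theorem and Proposition \ref{prop:Rich}, a very general $s\in W$ has smooth zero divisor and is rich. Consider the countably many components of $\sK(\sY/S)$ supplied by Proposition \ref{prop:Smooth}. Let $Z$ be the Zariski closure, in the generic fiber $\sY_\eta$, of the union of the images of their universal curves.

The closure of $Z$ in $\sY$ contains the image of $f_c$ for every good chain $c$. Since $s$ is rich, it contains $\Bl_\Gamma V_1$. If $Z$ were a proper subset of $\sY_\eta$, its closure would meet $Y_s$ in dimension at most $n-1$. Hence $Z=\sY_\eta$.

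The family and all these components are defined over a countable algebraically closed field. For $t\in S$ generic over that field, the fiber $\sY_t$ is a base extension of the generic fiber. So the images of genus zero stable maps are dense in $\sY_t$. \qed

\subsection{Proof of the corollaries}

\begin{obs}\label{obs:Small}
Let $\sX\to S$ be a flat projective family with fiber $X_0$ over $0$. Near a point of $D$, it is analytically given by $xy=tg$. The restrictions $g|_D$ define its class $s\in H^0(D,T^1)$. Assume that the zero divisor $\Gamma$ of $s$ is smooth. Then we may take $g$ as a coordinate near $\Gamma$. Blowing up the Weil divisor $V_1\subset\sX$ gives a small projective resolution whose special fiber is $Y_s$. After shrinking $S$, this is a smoothing of $Y_s$, and it agrees with $\sX$ over $S\setminus\{0\}$.
\end{obs}

\begin{proof}[Proof of Corollary \ref{cor:Anti}]
Write $-K_F=H_1+H_2+H_3$ with each $H_i$ very ample. In the first case, take $H_3$ to be the sum of two of the four given divisors. Choose general divisors
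\[V_1=\{f_1=0\}\in|H_1|,\qquad V_2=\{f_2=0\}\in|H_2+H_3|.\]
Their union is a Tyurin variety, by adjunction and the Lefschetz theorem, since $F$ is Fano.

In the first case every curve on $V_1$ has anticanonical degree at least three. In the second case $V_1$ has Picard number one. So $V_1$ is not generically a $\PP^1$-bundle. We have $T^1=-K_F|_D$, and the image $W$ of $H^0(F,-K_F)$ contains the product of the restrictions of the $H^0(F,H_i)$.

For very general $g\in H^0(F,-K_F)$, the pencil $f_1f_2=tg$ has very general class $g|_D\in W$. By Theorem \ref{thm:Main} and Observation \ref{obs:Small}, rational curves are dense on its very general member. That member is generic in $|-K_F|$ over a countable algebraically closed field of definition of $F$. All generic members are conjugate, so they share this property. A limit of rational curves is a union of rational curves, which gives the last assertion.
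\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Double}]
Let $D=\{f=0\}$ be a smooth anticanonical divisor, and let $g\in H^0(V,-2K_V)$ be very general. The family of double covers $y^2=f^2+tg$ has special fiber the Tyurin variety $V\cup_DV$, and its class is $g|_D$. If $-K_V=H_1+H_2$, the image of $H^0(V,-2K_V)$ contains the product of the restrictions of $H^0(V,H_1)$, $H^0(V,H_2)$ and $H^0(V,-K_V)$. We conclude as in the previous proof.
\end{proof}

\appendix
\section{Prerequisites on stable log maps}

\subsection{Maps to a smooth pair}\label{ss:Pairs}
Let $D$ be a smooth divisor in a projective manifold $V$, and put $\Theta=T_V(-\log D)$. Stable log maps to $(V,D)$ with fixed genus, class and contact orders form a proper Deligne--Mumford stack \cite[Theorem 1.2.1]{Ch}. Relative to the stack of log curves, the deformations and obstructions of a map $f$ lie in $H^0(f^*\Theta)$ and $H^1(f^*\Theta)$; see \cite[Section 2.5]{Ch} and \cite[Section 5]{GS}. If $H^1(f^*\Theta)=0$, the stack is log smooth at $f$. In that case $f$ is a limit of maps with smooth source, which meet $D$ only at the markings and with the prescribed orders.

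Step 3 of Proposition \ref{prop:Exist} uses the following log map. Two curves meet $D$ transversally at $q$, and are attached at the points $0$ and $1$ of a $\PP^1$ contracted to $q$. This $\PP^1$ is marked at $\infty$. Over the standard log point with generator $\epsilon$, a local equation of $D$ pulls back to $\epsilon/(\zeta(\zeta-1))$ on the contracted component. The contact order at $\infty$ is two. The map extends across each node once its smoothing parameter is taken to be $\epsilon$ times a suitable non-zero constant. The two constants can be chosen independently.

\subsection{Maps to a degeneration}\label{ss:Degenerations}
Let $\sY\to S$ be a projective semistable family of relative dimension $n$, smooth over $S\setminus\{0\}$. Assume that its special fiber has two smooth components meeting along $D$. Give $\sY$ and $S$ the log structures of the special fiber and of $0$. Let $\sK(\sY/S)$ be the stack of unmarked genus zero minimal stable log maps over $S$ \cite{AC,GS}. We use three facts.
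\begin{enumerate}
\item For each curve class, $\sK(\sY/S)$ is a Deligne--Mumford stack, proper over $S$. Its morphism to the stack of usual stable maps is finite, and is an isomorphism over $S\setminus\{0\}$. See \cite{Ch,AC,GS}, \cite[Corollary 1.2]{Wi}, and the summary in \cite[Section 1.1]{ACGS}.
\item The stack $\sK(\sY/S)$ has a perfect obstruction theory $(R\pi_*f^*T^{\log}_{\sY/S})^\vee$ relative to the stack of genus zero log curves over $S$, which has pure dimension $-2$ \cite[Section 5]{GS}. So in a class $\beta$, each irreducible component has dimension at least $n-2-K_{\sY}\cdot\beta$.
\item Let $f$ be an unmarked genus zero stable map to the special fiber with no component mapping into $D$. Then $f$ underlies a stable log map if and only if every point of $f^{-1}(D)$ is a node whose branches map to different components with equal contact orders. This is the predeformability condition of \cite{Li}; see \cite[Sections 5 and 6.1]{ACGS} and \cite{KLR}.
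\end{enumerate}

\end{document}
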